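\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}_2}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\depth}{depth}

\title[Diagonal coinvariants of hyperplane arrangements]{Diagonal coinvariants of hyperplane arrangements\\ and the bi-Hamiltonian operad}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We attach an algebra of diagonal coinvariants to a hyperplane arrangement and a generic linear form. We prove that its dimension is at least the number of bases of the arrangement, with equality for all Weyl arrangements. In type $A$ this extends Haiman's $(n+1)^{n-1}$ theorem to weighted power sums over any commutative ring. The proofs rest on a Solomon--Terao formula for the Tutte polynomial. We also realise both diagonal harmonics and the bi-Hamiltonian operad as invariant operations on flat bi-Hamiltonian manifolds.
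\end{abstract}
\maketitle

\section{Introduction.}

The ground field is $\C$ unless another ring is specified.

\subsection{Summary of results.}
We start from a classical object.

\begin{definition}
The algebra of \emph{diagonal coinvariants} $DR_n$ is the quotient of $\C[x_1,\ldots,x_n,y_1,\ldots,y_n]$ by the relations
$$
x_1^ay_1^b+\ldots+x_n^ay_n^b=0,\qquad a+b\ge1.
$$
\end{definition}

\begin{theorem}[Haiman \cite{Ha2}]\label{Haiman}
$$\dim DR_n=(n+1)^{n-1}.$$
\end{theorem}

Haiman's proof goes through the geometry of the Hilbert scheme of points in the plane. For a Weyl group of rank $r$ with Coxeter number $h$, the quotient by diagonal invariants can have dimension larger than the expected $(h+1)^r$ \cite{Ha1}; Gordon \cite{Go} constructed a further quotient of that dimension.

Bershtein, Dotsenko and Khoroshkin \cite{BDK} showed that $(n+1)^{n-1}$ is also the dimension of Feigin's double even Orlik--Solomon algebra $OS_2^+(n)$, which is dual to a component of the bi-Hamiltonian operad. They hoped for a new interpretation of diagonal coinvariants, and noted that the connection with hyperplane arrangements disappears when the generators are doubled.

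We show that diagonal coinvariants themselves belong to the theory of arrangements. The number $(n+1)^{n-1}$ is then to be read as the number of spanning trees of a complete graph, that is, the number of bases of the arrangement $A_n$.

Let $V$ be a vector space of dimension $r\ge1$. By an \emph{arrangement} we mean a finite set $\A$ of linear hyperplanes in $V$ with zero intersection. A \emph{basis} of $\A$ is a subset of $r$ hyperplanes with zero intersection. A linear form $\ell\in V^*$ is \emph{generic} if its restriction to every nonzero intersection of hyperplanes of $\A$ (including $V$) is nonzero.

\begin{definition}
The algebra of \emph{diagonal coinvariants} $DR(\A,\ell)$ is the quotient of $\C[V\times V]$ by the ideal consisting of the functions $\ell\circ\theta$, where $\theta\colon V\times V\to V$ is a polynomial map such that
$$
\theta(H\times H)\subset H\quad\text{for all }H\in\A.
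$$
\end{definition}

This algebra is bigraded. The group $GL_2$ acts on it through $V\times V=V\otimes\C^2$, so its Hilbert series $\Hilb(DR(\A,\ell);q,t)$ is a $GL_2$-character. Write $T_\A(s,t)$ for the Tutte polynomial. Our main result is

\begin{theorem}\label{Main}
Let $\ell$ be generic.
\begin{enumerate}
\item For every arrangement $\A$ the algebra $DR(\A,\ell)$ is finite-dimensional, and coefficientwise
$$
\Hilb(DR(\A,\ell);1,t)\ge T_\A(1,t).
$$
In particular, $\dim DR(\A,\ell)$ is at least the number of bases of $\A$.
\item If $\A$ is the reflection arrangement of a Weyl group, then equality holds, and the $GL_2$-character of $DR(\A,\ell)$ does not depend on $\ell$.
\end{enumerate}
\end{theorem}

\begin{remark}
The dimensions for $A_n$, $G_2$ and $B_3$ are $(n+1)^{n-1}$, $15$ and $68$. The inequality can be strict. For four planes in general position in $\C^3$, the only linear maps $\theta$ are $\lambda x+\mu y$. Hence the components of degree at most one already have dimension $5$, while there are $4$ bases.
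\end{remark}

The Tutte polynomial enters through the following formula. Denote a point of $V\times V$ by $(x,y)$. Let $\J^p(\A)$ be the space of $p$-forms in $dx$, with coefficients in $\C[x,y]$, whose restriction to every $H\times H$ is zero. It is bigraded by the degrees of the coefficients.

\begin{theorem}\label{Tutte}
For every arrangement, the series
$$
\Psi_\A(s;q,t)=(-1)^r\sum_{p=0}^r\Hilb(\J^p(\A);q,t)\,\bigl((1-s)(1-q)(1-t)-1\bigr)^p
$$
is a polynomial, symmetric in $q$ and $t$, and $\Psi_\A(s;1,t)=T_\A(s,t)$.
\end{theorem}

At $t=0$ this is the formula of Solomon and Terao \cite{ST} for the characteristic polynomial.

In type $A$ we find the relations and a basis explicitly. Let $K$ be a commutative ring. For $m=(m_1,\ldots,m_n)\in K^n$, let $DR_n(m)$ be the quotient of $K[x_1,\ldots,x_n,y_1,\ldots,y_n]$ by the relations
$$
m_1x_1^ay_1^b+\ldots+m_nx_n^ay_n^b=0,\qquad a+b\ge1.
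$$
We call $m$ \emph{nonresonant} if $m_I=\sum_{i\in I}m_i$ is invertible for every nonempty $I\subset[n]=\{1,\ldots,n\}$.

\begin{theorem}\label{Weights}
If $m$ is nonresonant, then $DR_n(m)$ is a free $K$-module of rank $(n+1)^{n-1}$. It has a basis indexed by trees on $\{0,\ldots,n\}$ that depends neither on $m$ nor on $K$. For $K=\C$ we have $DR_n(m)=DR(A_n,\sum m_ix_i)$.
\end{theorem}

Over a field the hypothesis is necessary. If $m_I=0$, the relations hold whenever the points $(x_i,y_i)$, $i\in I$, coincide and the others are zero, so the dimension is infinite. Theorem \ref{Haiman} is the case $K=\C$, $m=(1,\ldots,1)$; it is not used in our proofs.

The weights also provide the link with \cite{BDK}. In Section \ref{Operad} we allow them to be vectors, and interpret the dual of the resulting algebra as a space of invariant operations on a bi-Hamiltonian manifold. Scalar weights give $DR_n(m)$, and linearly independent weights give $OS_2^+(n)$.

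\begin{remark}
Several ingredients have predecessors. With one set of variables, $DR(\A,\ell)$ becomes a Solomon--Terao algebra \cite{AMMN}. Such algebras describe Hessenberg varieties \cite{AHMMS} and were applied to superspace coinvariants in \cite{ACKMR}. Our proof of Theorem \ref{Tutte} follows the localisation method of \cite{ST}. Other algebraic models of the Tutte polynomial, built from powers or products of linear forms, appear in \cite{AP,Be,RTW}.

For the braid arrangement, the ideal $\J$ occurs in the work of Gorsky and Hogancamp \cite{GH} on link homology. For a root system, Kivinen \cite{Ki} identified a trigonometric version of $\J^0$ with the equivariant homology of an affine Springer fibre, and the filtration in Section \ref{Weyl} imitates the paving of that fibre \cite{GKM}. Checking a statement in codimension two and extending it by a depth argument, as we do there, is also the method of Turner \cite{Tu} for Haiman's ideals in type~$A$. Carlsson and Oblomkov \cite{CO} filtered $DR_n$ by monomials in $y$ and found a monomial basis. The straightening in Section \ref{TypeA} is modelled on \cite{GS}, and bases made of products of roots appear in \cite{EHNT}.
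\end{remark}

\subsection{Plan of the paper.}
Section \ref{Defs} presents $DR(\A,\ell)$ as the top cohomology of a complex. Section \ref{Trees} describes the trees and the corresponding polynomials. In Section \ref{General} we compute the Euler characteristic of the complex. We then deform its differential so that only the top cohomology survives, which gives the lower bound. In Section \ref{Weyl} we show that for Weyl arrangements no deformation is needed. Section \ref{TypeA} proves Theorem \ref{Weights} by a direct upper bound and is independent of Section \ref{Weyl}. Section \ref{Operad} deals with the bi-Hamiltonian operad.

\section{Definitions and notation.}\label{Defs}

\subsection{Arrangements.}
Fix an arrangement $\A$, a generic form $\ell$, and an equation $\alpha_H\in V^*$ for each $H\in\A$. For $\B\subset\A$, let $\rk\B$ be the codimension of the intersection of the hyperplanes of $\B$, and let $Q_\B=\prod_{H\in\B}\alpha_H$. By definition,
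$$
T_\A(s,t)=\sum_{\B\subset\A}(s-1)^{r-\rk\B}(t-1)^{|\B|-\rk\B},
$$
so $T_\A(1,1)$ is the number of bases.

\subsection{The complexes $\J$ and $\LL$.}
Let $\Omega=\C[x]\otimes\Lambda V^*$ be the algebra of polynomial forms on $V$. For $\B\subset\A$ consider the ideals
\begin{gather*}
\J(\B)=\bigcap_{H\in\B}\bigl(\alpha_H(x),\,d\alpha_H(x),\,\alpha_H(y)\bigr)\subset\Omega\otimes\C[y],\\
\LL(\B)=\bigcap_{H\in\B}(\alpha_H,d\alpha_H)\subset\Omega.
\end{gather*}
Thus $\LL(\B)$ is the part of $\J(\B)$ of degree zero in $y$. A superscript $p$ denotes the subspace of $p$-forms. We use three differentials on $\J(\B)$: the de Rham differential $d$ with respect to $x$, the multiplication $\delta$ by $d\ell(x)$, and $\nabla=d+\delta$. All of them preserve the degree in $y$.

\begin{lemma}\label{basic}
Let $\B\subset\A$.
\begin{itemize}
\item[(i)] The inclusion of $Q_\B(y)\C[y]$, placed in degree zero, into $(\J(\B),d)$ is a quasi-isomorphism. This remains true if each component of fixed degree in $y$ is completed with respect to $x$.
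\item[(ii)] If $\rk\B<r$, then $\J(\B)$ is acyclic for both $\delta$ and $\nabla$.
\item[(iii)] The cohomology of $(\J(\B),\delta)$ is finite-dimensional.
\item[(iv)] $H^r(\J(\A),\delta)=DR(\A,\ell)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The contraction $\iota_E$ with the Euler field in $x$ preserves $\J(\B)$. On $p$-forms whose coefficients have degree $a$ in $x$, the operator $d\iota_E+\iota_Ed$ is multiplication by $a+p$. The part with $a+p=0$ is $Q_\B(y)\C[y]$.

(ii) Choose $v$ lying in all hyperplanes of $\B$ with $\ell(v)=1$. The contraction $\iota_v$ preserves $\J(\B)$, and
$$
\delta\iota_v+\iota_v\delta=1,\qquad \nabla\iota_v+\iota_v\nabla=1+\partial_v.
$$
The last operator is invertible on $\J(\B)$, since $\partial_v$ is locally nilpotent.

(iii) The differential $\delta$ is $\C[x,y]$-linear. Near a point $(x,y)\ne(0,0)$ the ideal $\J(\B)$ coincides with $\J(\B')$, where $\B'$ consists of the hyperplanes of $\B$ containing both $x$ and $y$. As $\rk\B'<r$, part (ii) shows that the cohomology is supported at the origin.

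(iv) Let $\mathrm{vol}$ be a constant volume form. Then $\J^r(\A)=\C[x,y]\,\mathrm{vol}$. The form $\iota_\theta\mathrm{vol}$ restricts to zero on $H\times H$ exactly when $\theta(H\times H)\subset H$. Finally, $\delta\iota_\theta\mathrm{vol}=(\ell\circ\theta)\,\mathrm{vol}$.
\end{proof}

\subsection{Free arrangements and depth.}\label{cited}
The following published results are used in Section \ref{Weyl}.
\begin{itemize}
\item[(a)] The hyperplanes corresponding to a lower ideal in the poset of positive roots form a free arrangement \cite[Theorem 1.1]{ABCHT}. If $\B$ is free, then all the modules of logarithmic forms $\Omega^p(\log\B)$ are free over $\C[x]$ \cite[Chapter 4]{OT}, and hence so are the modules $\LL^p(\B)=Q_\B\,\Omega^p(\log\B)$.
\item[(b)] A complex $L^0\to\ldots\to L^r$ of finitely generated free $\C[x_1,\ldots,x_r]$-modules with finite-dimensional cohomology is exact in degrees less than $r$. This is the Peskine--Szpiro acyclicity lemma.
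\item[(c)] For an exact sequence $0\to M'\to M\to M''\to0$ of finitely generated modules over a Noetherian local ring,
\begin{gather*}
\depth M'\ge\min(\depth M,\ \depth M''+1),\\
\depth M''\ge\min(\depth M'-1,\ \depth M).
\end{gather*}
\end{itemize}
For (b) and (c), see \cite[Chapter 1]{BH}.

\section{Combinatorial structures.}\label{Trees}

For $a=(a_1,\ldots,a_n)\in\mathbb{Z}_{\ge0}^n$ put $a_0=0$, and mark the points
$$
u_i=a_i+\frac{i}{n+1},\qquad i=0,\ldots,n,
$$
on the real line. No two of them differ by an integer. For $i\in[n]$ let
\begin{equation}\label{PC}
P_i=\{j: u_i-1<u_j<u_i\},\qquad C_i=\{j: u_j\ge u_i\}.
\end{equation}
Thus $j\in P_i$ if and only if either $j<i$ and $a_j=a_i$, or $j>i$ and $a_j=a_i-1$.

Take a tree $F$ on $\{0,\ldots,n\}$, rooted at $0$. Let $\pi(i)$ be the parent of $i$. Let $a_i$ be the number of descents (steps from a larger label to a smaller one) on the path from $0$ to $i$. Then $\pi(i)\in P_i$. Conversely, for any $a$, any choice of elements $\pi(i)\in P_i$ defines a tree, because $u_{\pi(i)}<u_i$, and $a$ counts its descents. So the pairs $(a,\pi)$ with $\pi(i)\in P_i$ for all $i$ are in bijection with the $(n+1)^{n-1}$ trees.

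\begin{definition}
Put $x_0=0$. To the tree $F$ corresponding to $(a,\pi)$ we assign the polynomial $b_F=f_\pi\,y_1^{a_1}\cdots y_n^{a_n}$, where
$$
f_\pi=\prod_{i=1}^n\ \prod_{j:\ u_{\pi(i)}<u_j<u_i}(x_i-x_j).
$$
\end{definition}

\begin{example}
For $n=2$ the paths $0$--$1$--$2$, $1$--$0$--$2$ and $0$--$2$--$1$ give the polynomials $1$, $x_2-x_1$ and $y_1$.
\end{example}

\section{The case of an arbitrary arrangement.}\label{General}

\subsection{A formula for the Tutte polynomial.}
For $\B\subset\A$ consider the complex $C(\B)$ with terms
$$
C^j(\B)=\bigoplus_{\B'\subset\B,\ |\B\setminus\B'|=j}\J(\B').
$$
Its differential $\partial$ is the sum of the inclusions $\J(\B')\subset\J(\B'\setminus\{H\})$, taken with the usual signs of a cube.

\begin{lemma}\label{cube}
If $\rk\B=r$, the cohomology of $(C(\B),\partial)$ is finite-dimensional.
\end{lemma}

\begin{proof}
Invert $\alpha_H(x)$ or $\alpha_H(y)$ for some $H\in\B$. All the inclusions in the direction $H$ become isomorphisms, so the complex becomes acyclic. Hence the cohomology is a finitely generated $\C[x,y]$-module supported at the origin.
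\end{proof}

\begin{proof}[Proof of Theorem \ref{Tutte}]
Exchanging $x$ and $y$ in the coefficients preserves $\J^p(\A)$, which gives the symmetry. Put
$$
h_\B(q,t,z)=\sum_p\Hilb(\J^p(\B);q,t)z^p,\qquad
g_\B=\sum_{\B'\subset\B}(-1)^{|\B\setminus\B'|}h_{\B'}.
$$
Then $h_\A=\sum_{\B\subset\A}g_\B$, and $g_\B$ is the graded Euler characteristic of $(C(\B),\partial)$.

Let $X$ be the intersection of the hyperplanes of $\B$, and split $V\simeq X\oplus V/X$. Then $C(\B)$ is the tensor product of $\C[X\times X]\otimes\Lambda X^*$ with the analogous complex for $\B$ in $V/X$. By Lemma \ref{cube},
$$
g_\B=\left(\frac{1+z}{(1-q)(1-t)}\right)^{r-\rk\B}g'_\B
$$
for some polynomial $g'_\B(q,t,z)$. Consequently
$$
\Psi_\A(s;q,t)=(-1)^r\sum_{\B\subset\A}(1-s)^{r-\rk\B}\,g'_\B\bigl(q,t,(1-s)(1-q)(1-t)-1\bigr)
$$
is a polynomial. Its value at $q=1$ involves only the polynomials $g'_\B(1,t,-1)$.

We compute these along the line $z=-q$. Lemma \ref{basic}(i) gives $h_\B(q,t,-q)=t^{|\B|}(1-t)^{-r}$. Hence $g_\B(q,t,-q)=(t-1)^{|\B|}(1-t)^{-r}$, and
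$$
g'_\B(q,t,-q)=(-1)^{\rk\B}(t-1)^{|\B|-\rk\B}.
$$
Setting $q=1$, we obtain the defining sum for $T_\A(s,t)$.
\end{proof}

Taking $s=1$, we get

\begin{corollary}\label{Euler}
We have
$$
\sum_p(-1)^{r-p}\Hilb\bigl(H^p(\J(\A),\delta);q,t\bigr)=\Psi_\A(1;q,t),
$$
and at $q=1$ this polynomial equals $T_\A(1,t)$.
\end{corollary}

\subsection{A lower bound for $\dim DR(\A,\ell)$.}

\begin{proposition}\label{twisted}
For every $\B\subset\A$ and $p<r$ we have $H^p(\J(\B),\nabla)=0$.
\end{proposition}

\begin{proof}
We use induction on $|\B|$. By Lemma \ref{basic}(ii) we may assume $\rk\B=r$. Let $C$ be the total complex of the bounded double complex $(C(\B),\partial,\nabla)$.

Consider the projection $C\to C^0(\B)=\J(\B)$. Its kernel consists of the columns with $j\ge1$. By the inductive hypothesis it has no cohomology in degrees $\le r$. So $H^p(C)\to H^p(\J(\B),\nabla)$ is onto for $p<r$, and it suffices to show that $H^p(C)=0$ for $p<r$.

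In each degree in $y$, complete $C$ with respect to $x$; that is, replace the sum of the homogeneous components by their product. By Lemma \ref{cube} this does not change the cohomology of $\partial$, and so it does not change the total cohomology. In the completion we can multiply by $e^{\ell(x)}$. This operator commutes with $\partial$ and satisfies $d\circ e^{\ell}=e^{\ell}\circ\nabla$. We may therefore replace $\nabla$ by $d$.

By Lemma \ref{basic}(i), we are left with the cube formed by the ideals $Q_{\B'}(y)\C[y]$ and their inclusions. Identify each of these ideals with $\C[y]$. The inclusions become multiplications by the forms $\alpha_H(y)$, so this is the cochain Koszul complex of the sequence $(\alpha_H(y))_{H\in\B}$. That sequence generates the ideal of the origin, which has depth $r$. Hence the cohomology vanishes in degrees less than $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(1)]
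Finite dimensionality follows from Lemma \ref{basic}. Fix a degree $j$ in $y$. Let $M$ be the corresponding component of $\J(\A)$, and let $M_N\subset M$ consist of the forms whose coefficients have degree at most $N$ in $x$.

The differential $\delta$ preserves this degree and $d$ lowers it. For large $N$ the quotient $M/M_N$ is acyclic for $\delta$ by Lemma \ref{basic}(iii). By induction on the degree of a cocycle, it is then acyclic for $\nabla$. So the finite-dimensional space $M_N$ computes the cohomology of both differentials, and the two Euler characteristics coincide. By Proposition \ref{twisted} and Corollary \ref{Euler}, $\dim H^r(M_N,\nabla)$ is the coefficient of $t^j$ in $T_\A(1,t)$.

For $c\ne0$ the differential $\delta+cd$ is conjugate to $\nabla$ by a rescaling of the homogeneous components. Letting $c$ tend to zero, we get
$$
\dim H^r(M_N,\delta)\ge\dim H^r(M_N,\nabla).
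$$
The left-hand side is the dimension of the part of $DR(\A,\ell)$ of degree $j$ in~$y$.
\end{proof}

\section{The case of Weyl arrangements.}\label{Weyl}

Let $\Phi\subset V^*$ be a reduced crystallographic root system of rank $r$, and let $\A$ be its arrangement. Let $\Lambda\subset V_{\mathbb{R}}$ be the coroot lattice, and fix an invariant inner product on $V_{\mathbb{R}}$. We shall prove that $H^p(\J(\A),\delta)=0$ for $p<r$. To do so, we replace $\C[y]$ by the group algebra of $\Lambda$ and order the exponents by their distance from a generic point.

\subsection{Leading coefficients.}
Choose $\varepsilon\in V_{\mathbb{R}}$ so that the vectors of $U=\varepsilon+\Lambda$ have pairwise distinct lengths, and no root takes an integer value on them. This excludes only countably many affine hyperplanes. For a finite sum $\omega=\sum_{v\in U}\omega_ve^v$ with $\omega_v\in\Omega$, and for $\alpha\in\Phi$, consider the condition
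\begin{equation}\tag{$*_\alpha$}
\sum_{k\in\mathbb{Z}}\omega_{v+k\alpha^\vee}\in(\alpha,d\alpha)\quad\text{for all }v\in U.
\end{equation}
Let $\K$ be the space of sums satisfying all these conditions. Equivalently,
\begin{equation}\label{trig}
e^{-\varepsilon}\K=\bigcap_{\alpha\in\Phi}\bigl(\alpha,\,d\alpha,\,1-e^{\alpha^\vee}\bigr)\subset\Omega\otimes\C[\Lambda].
\end{equation}

For $u\in U$ put $G_u=\bigoplus_{|v|\le|u|}\Omega e^v$ and $\K_{\le u}=\K\cap G_u$. Let $\K_{<u}$ be the kernel of the map $\omega\mapsto\omega_u$ on $\K_{\le u}$. Put also
$$
\A_u=\{\ker\alpha:\ \alpha\in\Phi,\ 0<\alpha(u)<1\}.
$$
If we declare a root positive when $\alpha(u)>0$, the roots defining $\A_u$ form a lower ideal. So the modules $\LL^p(\A_u)$ are free by \ref{cited}(a).

We have
\begin{equation}\label{norm}
|u-k\alpha^\vee|^2-|u|^2=|\alpha^\vee|^2\,k\,(k-\alpha(u)).
\end{equation}
Thus, if $0<\alpha(u)<1$, then $u$ is the shortest vector of $u+\mathbb{Z}\alpha^\vee$. It follows from $(*_\alpha)$ that $\omega_u\in\LL(\A_u)$ for every $\omega\in\K_{\le u}$. The converse is the main step of the proof.

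\begin{proposition}\label{onto}
For every $u\in U$ the map $\K_{\le u}\to\LL(\A_u)$, $\omega\mapsto\omega_u$, is surjective.
\end{proposition}

\subsection{Root systems of rank at most two.}

\begin{lemma}\label{ranktwo}
Let $\Phi'$ be the set of roots lying in a subspace of $V^*$ of dimension at most two. Let $u\in U$ and $I=\{\alpha\in\Phi':0<\alpha(u)<1\}$. Then every element of $\LL(I)=\bigcap_{\alpha\in I}(\alpha,d\alpha)$ equals $\omega_u$ for some $\omega\in G_u$ satisfying $(*_\alpha)$ for all $\alpha\in\Phi'$.
\end{lemma}

\begin{proof}
The coefficients $\omega_u$ of such sums form an ideal $M\subset\Omega$ closed under $d$. We first show that it is enough to prove $Q_I\in M$, where $Q_I=\prod_{\alpha\in I}\alpha$.

If $|I|\le1$, then $\LL(I)=(Q_I,dQ_I)$. If $|I|\ge2$, choose a basis $x_1,x_2$ of the span of $\Phi'$ and put $\sigma=x_1dx_2-x_2dx_1$. Then
$$
\LL(I)=(Q_I,\,dQ_I,\,\sigma,\,d\sigma).
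$$
Indeed, this may be checked in the two variables $x_1,x_2$, where only $1$-forms need an argument. For a $1$-form $\tau\in\LL(I)$ we have $\iota_E\tau=gQ_I$ with $g$ a polynomial. So $\tau-g\,dQ_I/|I|$ is killed by $\iota_E$, and is a multiple of $\sigma$. Since $\sigma\in(\alpha,d\alpha)$ for all $\alpha\in\Phi'$, the element $\sigma e^u$ shows that $\sigma\in M$.

We now prove that $Q_I\in M$. Let $\Phi'_+=\{\alpha\in\Phi':\alpha(u)>0\}$, and let $W'$ be the Weyl group of $\Phi'$. If $\lambda$ is dominant and $u-\lambda$ is strictly dominant for $\Phi'_+$, then
\begin{equation}\label{dominant}
|u|^2-|u-\lambda+w\lambda|^2=2(u-\lambda,\lambda-w\lambda)>0\quad\text{for }w\in W',\ w\lambda\ne\lambda.
\end{equation}

Suppose first that the roots of $\Phi'_+$ are pairwise orthogonal, or that $I$ is empty. Take
$$
\omega=Q_I\,e^u\prod_{\alpha\in\Phi'_+\setminus I}(1-e^{-\alpha^\vee}).
$$
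It satisfies the required conditions $(*_\alpha)$, and $\omega_u=Q_I$. In the orthogonal case $\omega\in G_u$ by \eqref{norm}. For empty $I$ this follows from the Weyl denominator formula and \eqref{dominant}, with $\lambda$ the half-sum of the positive coroots.

In the remaining cases $\Phi'$ is of type $A_2$, $B_2$ or $G_2$, and $I$ contains a simple root. We shall find a finite set $N\subset\Lambda$, containing $0$, with the following properties.
\begin{itemize}
\item[(i)] Any two points of $N$ differ by an integer multiple of a coroot of $\Phi'$, and no three points are collinear.
\item[(ii)] $N\setminus\{0\}$ consists of one multiple of $\gamma^\vee$ for each $\gamma\in\Phi'_+\setminus I$.
\item[(iii)] $|u-\nu|<|u|$ for all $\nu\in N\setminus\{0\}$.
\end{itemize}
Given such a set, put
$$
\omega=\sum_{\nu\in N}\frac{\prod_{\gamma\in\Phi'_+}\gamma(x)}{\prod_{\nu'\in N\setminus\{\nu\}}(\nu-\nu',x)}\;e^{u-\nu}.
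$$
The coefficients are polynomials by (i). If a line parallel to $\gamma^\vee$ contains exactly one point of $N$, the corresponding coefficient is divisible by $\gamma$. If it contains two points $\nu_1,\nu_2$, their coefficients are opposite modulo $\gamma$, because $(\nu_1,x)\equiv(\nu_2,x)$ modulo $\gamma$. So $(*_\gamma)$ holds. By (ii) and (iii), $\omega\in G_u$ and $\omega_u$ is a nonzero scalar multiple of $Q_I$.

It remains to construct $N$. Let $\alpha,\beta$ be the simple roots. There are two possibilities.

\begin{enumerate}
\item Only one simple root lies in $I$, say $\alpha(u)<1<\beta(u)$. Then $I=\{\alpha\}$. Let $\lambda$ be the fundamental coweight of $\Phi'$ with $\alpha(\lambda)=0$ and $\beta(\lambda)=1$, and put $N=\lambda-W'\lambda$. The orbit $W'\lambda$ is a regular polygon with symmetry group $W'$. Any two of its vertices are exchanged by a reflection, which gives (i) and (ii). Property (iii) is \eqref{dominant}.

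\item Both simple roots lie in $I$. The other positive roots form a chain in the root poset, and $\Phi'_+\setminus I$ consists of the top $k$ of them for some $k\ge0$. Take $\alpha$ short, and write $(i,j)$ for $i\alpha^\vee+j\beta^\vee$. Listed from the highest root down, the coroots of the non-simple positive roots are
\begin{align*}
A_2&:\ (1,1);\\
B_2&:\ (1,1),\ (1,2);\\
G_2&:\ (1,2),\ (1,1),\ (2,3),\ (1,3).
\end{align*}
Let $N$ consist of $0$ and the first $k$ vectors of the list, with one exception: for $G_2$ and $k=4$ replace $(1,2)$ by $(2,4)$. Properties (i) and (ii) are seen by inspection, and (iii) follows from \eqref{norm}. For the exceptional vector we need the highest root to exceed $2$ on $u$. This holds because $(3\alpha+2\beta)(u)>2(\alpha+\beta)(u)>2$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Root systems of arbitrary rank.}

\begin{proof}[Proof of Proposition \ref{onto}]
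Fix $p$ and use induction on $|u|$. By the inductive hypothesis $\K^p_{<u}$ is a finite iterated extension of free modules $\LL^p(\A_v)$, so it is free. We have exact sequences of finitely generated $\C[x]$-modules
$$
0\to\K^p_{<u}\to\K^p_{\le u}\to Y\to0,\qquad 0\to Y\to\LL^p(\A_u)\to Z\to0.
$$
Suppose that $Z\ne0$, and let $\mathfrak p$ be a minimal prime of its support.

Assume first that $\mathfrak p$ has height at most two. Then Lemma \ref{ranktwo} applies to $\Phi'=\Phi\cap\mathfrak p$. Any $\tau\in\LL^p(\A_u)$ equals $\omega_u$ for some $\omega\in G_u^p$ satisfying $(*_\alpha)$ for $\alpha\in\Phi'$. Let $g$ be the product of the roots outside $\Phi'$. Then $g\omega\in\K_{\le u}$, so $g\tau\in Y$. As $g\notin\mathfrak p$, this gives $Z_{\mathfrak p}=0$, a contradiction.

So $\mathfrak p$ has height at least three. Localise at $\mathfrak p$. The conditions $(*_\alpha)$ embed $G^p_u/\K^p_{\le u}$ into a finite sum of free modules over the rings $\C[x]/(\alpha)$. Hence this quotient has depth at least one. Applying \ref{cited}(c) three times, we find successively
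$$
\depth\K^p_{\le u}\ge2,\qquad \depth Y\ge2,\qquad\depth Z\ge1.
$$
But $Z_{\mathfrak p}$ is nonzero of finite length, so its depth is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(2)]
The subcomplexes $\K_{\le u}$ form an exhaustive increasing filtration of $(\K,\delta)$. By Proposition \ref{onto}, its successive quotients are the complexes $(\LL(\A_u),\delta)$. These consist of free modules, and their cohomology is finite-dimensional by Lemma \ref{basic}(iii). By \ref{cited}(b) they are exact in degrees less than $r$. Hence $H^p(\K,\delta)=0$ for $p<r$.

The substitution $e^\lambda\mapsto\exp(\lambda,y)$ identifies $\C[[y]]$ with the completion of $\C[\Lambda]$ at the identity. Thus $\C[[y]]$ is flat over both $\C[\Lambda]$ and $\C[y]$. In this ring $1-e^{\alpha^\vee}$ equals $\alpha(y)$ times a unit. Flat base change commutes with finite intersections, so \eqref{trig} gives an isomorphism of complexes
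$$
\K\otimes_{\C[\Lambda]}\C[[y]]\simeq\J(\A)\otimes_{\C[y]}\C[[y]].
$$
The cohomology of $(\J(\A),\delta)$ is graded and finite-dimensional, so it is unchanged by this base change. Therefore $H^p(\J(\A),\delta)=0$ for $p<r$. Corollary \ref{Euler} now gives
$$
\Hilb(DR(\A,\ell);q,t)=\Psi_\A(1;q,t).
$$
This polynomial does not depend on $\ell$, and equals $T_\A(1,t)$ at $q=1$.
\end{proof}

\begin{corollary}
For a Weyl arrangement, $\Psi_\A(1;q,t)$ is a nonnegative integer combination of Schur polynomials in $q,t$ which specialises to $T_\A(1,t)$.
\end{corollary}

\begin{remark}
The lattice is essential in this proof. We have not settled the cases $H_3$ and $H_4$, nor described all the arrangements for which equality holds.
\end{remark}

\section{The case of the symmetric group.}\label{TypeA}

\subsection{An upper bound for $\dim DR_n(m)$.}
Let $K$ be a commutative ring and let $m\in K^n$ be nonresonant.

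\begin{proposition}\label{span}
The polynomials $b_F$ span $DR_n(m)$ over $K$.
\end{proposition}

Denote the ideal of relations by $\mathfrak a$. It contains $\sum_cm_c\varphi(x_c,y_c)$ for every polynomial $\varphi(X,Y)$ with coefficients in $K[x,y]$ and zero constant term. Fix $a\in\mathbb{Z}^n_{\ge0}$, and put $\|a\|=\sum u_i^2$. With the notation \eqref{PC}, let
$$
p_i(X)=\prod_{j\in P_i}(X-x_j),\qquad g_i=\sum_{c\in C_i}m_c\,p_i(x_c),\qquad i\in[n].
$$

\begin{lemma}\label{straight}
Modulo $\mathfrak a$, the polynomial $g_iy^a$ is a $K[x]$-linear combination of monomials $y^{a'}$ with $\|a'\|<\|a\|$.
\end{lemma}

\begin{proof}
If $a_i=0$, then $P_i$ contains $0$ and is the complement of $C_i$. So $p_i(0)=0$, and $g_i=\sum_{c=1}^nm_cp_i(x_c)\in\mathfrak a$.

Let $a_i\ge1$. Then $0\notin P_i$, and $a_c\ge1$ for all $c\in C_i$. Put $k=|C_i|$ and $D=[n]\setminus P_i$. For $I\subset[n]$, write $y_I=\prod_{j\in I}y_j$, and let $e_s(I)$ be the elementary symmetric polynomial in the $y_j$, $j\in I$. Take
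$$
\varphi(X,Y)=p_i(X)\sum_{s=1}^k(-1)^{s-1}Y^se_{k-s}(D).
$$
Then $\varphi(x_c,y_c)$ is zero for $c\in P_i$, and equals $p_i(x_c)\,y_c\,e_{k-1}(D\setminus\{c\})$ for $c\in D$. Hence
$$
\sum_{I\subset D,\ |I|=k}y_I\sum_{c\in I}m_cp_i(x_c)\in\mathfrak a.
$$
Multiply this by $y^a/y_{C_i}$. The term with $I=C_i$ is $g_iy^a$. In any other term, some points $u_c\ge u_i$ are lowered by one, and equally many points $u_j<u_i-1$ are raised by one. Each such pair changes $\|a\|$ by $2(u_j-u_c+1)<0$.
\end{proof}

\begin{lemma}\label{contract}
The polynomials $f_\pi$, where $\pi(i)\in P_i$ for all $i$, span the algebra $K[x]/(g_1,\ldots,g_n)$ over $K$.
\end{lemma}

\begin{proof}
The statement makes sense for any distinct real numbers $u_0,\ldots,u_n$ of which $u_0$ is the smallest. We prove it in this generality, for all nonresonant weights, by induction on $n$.

Let $u_c$ be the largest point. List $P_c=\{j_1,\ldots,j_w\}$ so that $u_{j_1}>\ldots>u_{j_w}$. Consider the chain of principal ideals of our algebra generated by
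$$
v_l=\prod_{s<l}(x_c-x_{j_s}),\qquad l=1,\ldots,w+1.
$$
Here $v_1=1$, and $v_{w+1}=g_c/m_c$ is zero in the algebra. The $l$th quotient of the chain is generated by $v_l$ as a module over $K[x]/(g_1,\ldots,g_n,x_c-x_{j})$, where $j=j_l$.

Substitute $x_c=x_j$ into $g_i$ for $i\ne c$. As $u_j>u_c-1>u_i-1$, the index $j$ lies in $P_i$ or in $C_i$. In the first case the summand with index $c$ vanishes. In the second case it merges with the summand with index $j$. In both cases we get the polynomial $g_i$ of the configuration without $u_c$, with $m_j$ replaced by $m_j+m_c$ (no weight changes if $j=0$). These weights are nonresonant. By induction, the $l$th quotient is spanned by the $f_\pi$ with $\pi(c)=j_l$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{span}]
By the two lemmas, modulo $\mathfrak a$ and the submodules $K[x]y^{a'}$ with $\|a'\|<\|a\|$, the module $K[x]y^a$ is spanned over $K$ by the $f_\pi y^a$. Induction on $\|a\|$ finishes the proof.
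\end{proof}

\subsection{A lower bound for $\dim DR_n(m)$.}

\begin{proof}[Proof of Theorem \ref{Weights}]
First let $K=\C$. Realise $A_n$ in $\C^n$ by the hyperplanes $x_i=x_j$, $0\le i<j\le n$, where $x_0=0$. Its bases are the trees on $\{0,\ldots,n\}$. Every nonzero intersection of these hyperplanes contains the characteristic vector of a nonempty subset of $[n]$. So $\ell=\sum m_ix_i$ is generic.

For $a+b\ge1$ the map $\theta=(x_1^ay_1^b,\ldots,x_n^ay_n^b)$ takes each $H\times H$ to $H$. Hence $DR(A_n,\ell)$ is a quotient of $DR_n(m)$. By Proposition \ref{span} and Theorem \ref{Main}(1),
$$
(n+1)^{n-1}\ge\dim DR_n(m)\ge\dim DR(A_n,\ell)\ge(n+1)^{n-1}.
$$
So the two algebras coincide, and the $b_F$ form a basis.

Now let $K_0$ be the polynomial ring $\mathbb{Z}[m_1,\ldots,m_n]$ with all the $m_I$ inverted. The $b_F$ span $DR_n(m)$ over $K_0$. They are linearly independent, because $K_0$ embeds into $\C$. Any nonresonant $m\in K^n$ defines a homomorphism $K_0\to K$, and the theorem follows by base change.
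\end{proof}

\section{The bi-Hamiltonian operad.}\label{Operad}

\subsection{The operad $\PP$.}
The operad $\PP$ describes a commutative associative product $\star$ together with two compatible Poisson brackets. It has a coproduct $\Delta$, determined by $\Delta(\star)=\star\otimes\star$ and $\Delta(\{,\}_s)=\{,\}_s\otimes\star+\star\otimes\{,\}_s$.

The commutative algebra $OS_2^+(n)$ has generators $x_{ij}=-x_{ji}$ and $y_{ij}=-y_{ji}$. Its relations say that for all $\lambda,\mu$ the elements $v_{ij}=\lambda x_{ij}+\mu y_{ij}$ satisfy
\begin{equation}\label{Arnold}
v_{ij}^2=0,\qquad v_{ij}v_{jl}+v_{jl}v_{li}+v_{li}v_{ij}=0.
\end{equation}
The main theorem of \cite{BDK} identifies the algebras $OS_2^+(n)$ and $\PP(n)^*$. Under this identification $x_{ij}$ and $y_{ij}$ are dual to the operations with the single bracket $\{a_i,a_j\}_1$ and $\{a_i,a_j\}_2$, respectively.

\subsection{Invariant operations.}
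On the space with coordinates $z,\xi,\eta\in\C^k$ consider the compatible Poisson structures
$$
\sum_{c=1}^k\partial_{z_c}\wedge\partial_{\xi_c},\qquad\sum_{c=1}^k\partial_{z_c}\wedge\partial_{\eta_c}.
$$
Call a polynomial vector field \emph{bi-Hamiltonian} if it is Hamiltonian for both structures. For $\nu\in\C^k$ put $\mathcal F_\nu=e^{\nu\cdot z}\,\C[\xi,\eta]$.

\begin{definition}
Let $m_1,\ldots,m_n\in\C^k$. The space $\N(m)$ consists of the polydifferential operators with constant coefficients
$$
\mathcal F_{m_1}\otimes\ldots\otimes\mathcal F_{m_n}\to\mathcal F_{m_1+\ldots+m_n}
$$
that commute with all bi-Hamiltonian vector fields. The commutative algebra $E(m)$ is generated by the coordinates of vectors $\xi^i,\eta^i\in\C^k$, $i\in[n]$, with relations
\begin{equation}\label{Erel}
\sum_{i=1}^n(w\cdot m_i)(w\cdot\xi^i)^a(w\cdot\eta^i)^b=0,\qquad w\in\C^k,\ a+b\ge1.
\end{equation}
\end{definition}

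Bi-Hamiltonian fields are derivations of the product and of both brackets. So there is a natural map $\PP(n)\to\N(m)$.

\begin{theorem}
\begin{enumerate}
\item The space $\N(m)$ is the graded dual of $E(m)$.
\item If $k=1$, then $E(m)=DR_n(m)$. Thus $\dim\N(m)=(n+1)^{n-1}$ for nonresonant $m$, and $\N(1,\ldots,1)$ is the space of diagonal harmonics.
\item The transpose of $\PP(n)\to\N(m)$ is the algebra homomorphism
$$
E(m)\to OS_2^+(n),\qquad\xi^i\mapsto\sum_{j\ne i}x_{ji}m_j,\quad\eta^i\mapsto\sum_{j\ne i}y_{ji}m_j.
$$
It is an isomorphism if $m_1,\ldots,m_n$ are linearly independent.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) A bi-Hamiltonian field kills both $\eta$ and $\xi$. So its two Hamiltonians $h,h'$ do not depend on $z$, and the field is $\sum g_c\partial_{z_c}$ with $g_c=\partial h/\partial\xi_c=\partial h'/\partial\eta_c$. We may assume that the $g_c$ have bidegree $(a,b)$. Their derivatives of order $(a,b)$ then form a tensor symmetric in all $a+b+1$ indices. Symmetric tensors are spanned by powers of vectors. Hence bi-Hamiltonian fields are exactly the linear combinations of the fields
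$$
(w\cdot\xi)^a(w\cdot\eta)^b\,(w\cdot\partial_z).
$$
Such a field acts on $\mathcal F_\nu$ as multiplication by $(w\cdot\nu)(w\cdot\xi)^a(w\cdot\eta)^b$.

Evaluation at the origin identifies operators with constant coefficients with linear functionals on $\C[\xi^1,\eta^1,\ldots,\xi^n,\eta^n]$ that vanish in large degrees. The space of bi-Hamiltonian fields is stable under translations, so invariance may be tested at the origin. There it says that the functional vanishes on the ideal generated by \eqref{Erel}.

(2) This follows from the definitions, part (1) and Theorem \ref{Weights}.

(3) Take a monomial of $\PP(n)$. Suppose that a bracket of the first type in it has the sets of arguments $I$ on the left and $J$ on the right. Assign to this bracket the derivation
$$
\sum_{i\in I,\ j\in J}\bigl(m_i\cdot\partial_{\xi^j}-m_j\cdot\partial_{\xi^i}\bigr).
$$
For a bracket of the second type use $\eta$ instead of $\xi$. The functional corresponding to the monomial is the product of these derivations, followed by evaluation at zero. On a product of two polynomials, the Leibniz rule distributes the derivations exactly as $\Delta$ distributes the brackets. So the transposed map is multiplicative. Its values on the generators are read off from the monomials with one bracket.

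Now let the $m_i$ be independent, so that $w_i=w\cdot m_i$ are independent variables. The linear relations in \eqref{Erel} say precisely that $\xi^i=\sum_jx_{ji}m_j$ and $\eta^i=\sum_jy_{ji}m_j$ for some skew-symmetric families $x_{ji},y_{ji}\in E(m)$. The quadratic relations become
$$
\sum_iw_i\Bigl(\sum_jw_jv_{ji}\Bigr)^2=0,\qquad v_{ji}=\lambda x_{ji}+\mu y_{ji}.
$$
The coefficients of $w_iw_j^2$ and $w_iw_jw_l$ give the relations \eqref{Arnold}. We obtain a surjection $OS_2^+(n)\to E(m)$. Its composition with $E(m)\to OS_2^+(n)$ is the identity, so both maps are isomorphisms.
\end{proof}

\begin{remark}
Invariant operations for a single symplectic bracket were studied by Mathieu \cite{Ma}. The theorem places Haiman's and Feigin's algebras in one construction. It does not derive either dimension formula from the other.
\end{remark}

\end{document}
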